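\documentclass[10pt,oneside]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=1in,vmargin=1.1in]{geometry}

\newcommand{\FS}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\bkrh}{\mathbf{\Phi}}
\newcommand{\perm}{\mathfrak{S}}
\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pps}[theorem]{Proposition}
\newtheorem{crl}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of Scala's theorem]{A short proof of Scala's theorem on tautological bundles over the Hilbert scheme of points on a surface}
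\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a line bundle on a smooth quasi-projective surface $X$ and let $L^{[n]}$ be the associated tautological bundle on the Hilbert scheme $X^{[n]}$. Scala determined the Bridgeland--King--Reid transform of $L^{[n]}$ and of all its tensor powers, and deduced the Hilbert--Chow direct images and the cohomology of $L^{[n]}\tens L^{[n]}$ and $\Lambda^kL^{[n]}$. His proof and its later simplification rest on Haiman's $n!$ and vanishing theorems, and through them on the polygraph theorem and the derived McKay correspondence. We prove all these statements without assuming any of the four results. The main step is a depth estimate, which shows that a natural complex on $X^n\times X^k$ is symmetric in $n$ and $k$. The two theorems of Haiman are obtained along the way.
\end{abstract}

\maketitle

\section*{Introduction}

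This article is concerned with tautological bundles on the Hilbert scheme $X^{[n]}$ of $n$ points on a smooth quasi-projective complex surface $X$. A line bundle $L$ on $X$ defines a bundle $L^{[n]}$ of rank $n$ on $X^{[n]}$, with fibre $H^0(L|_\xi)$ at $\xi$. Let $\mu:X^{[n]}\to S^nX$ be the Hilbert--Chow morphism and let $B^n=(X^{[n]}\times_{S^nX}X^n)_{\rm red}$ be the isospectral Hilbert scheme, with projections $p$ to $X^n$ and $q$ to $X^{[n]}$. By the work of Bridgeland, King and Reid \cite{BKR} and of Haiman \cite{Haiman2001}, the functor
$$\bkrh=\RR p_*\circ q^*:\DD^b(X^{[n]})\lra \DD^b_{\perm_n}(X^n)$$
is an equivalence.

Scala \cite{Scala} computed the effect of $\bkrh$ on tautological bundles. He introduced a \v Cech complex $\mc C_L^\bullet$, whose term $\mc C^a_L=\bigoplus_{|I|=a+1}L_I$ is a sum of copies of $L$ on the partial diagonals of $X^n$, and proved that
\begin{equation*}\bkrh(L^{[n]})\simeq \mc C^\bullet_L .\tag{A}\end{equation*}
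For every $k$ he constructed a morphism from the $k$-fold derived tensor power,
\begin{equation*}\alpha:\mc C^\bullet_L\tens^L\cdots\tens^L\mc C^\bullet_L\lra\bkrh\big((L^{[n]})^{\tens k}\big),\tag{B}\end{equation*}
and showed that its target is a sheaf and that $H^0(\alpha)$ is the quotient by the torsion subsheaf. The target is then the term $E^{0,0}_\infty$ of the hyperderived spectral sequence of the source. From the invariants of this spectral sequence he obtained
\begin{gather*}
\RR\mu_*(L^{[n]}\tens L^{[n]})\simeq\big[(\mc C^0_L\tens\mc C^0_L)^{\perm_n}\twoheadrightarrow(\mc C^1_L\tens\mc C^0_L)^{\perm_n}\big],\tag{C}\\
\RR\mu_*(\Lambda^kL^{[n]})\simeq(\Lambda^k\mc C^0_L)^{\perm_n},\tag{D}
\end{gather*}
and hence the cohomology of $L^{[n]}\tens L^{[n]}$ and of $\Lambda^kL^{[n]}$, extending formulas of Danila \cite{Danila2001,Danila2004}.

The difficulty of (A) and (B) lies in Haiman's vanishing theorem \cite{Haiman2002}, which is quoted in \cite{Scala}. Its proof uses the theorem of \cite{BKR} and two results of \cite{Haiman2001}: the Gorenstein property of $B^n$, known as the $n!$ theorem, and the freeness theorem for polygraphs. (Scala reports a separate proof of the case $k=1$ of the vanishing theorem in his thesis.) The simplest later treatment that we know is Krug's \cite{Krug}. It removes the spectral sequence from the cohomology computations, but it takes the $n!$ theorem and (A) as input and does not reprove (B). Ginzburg \cite{Ginzburg} and Losev \cite{Losev} have given other proofs that the normalization of $B^n$ is Gorenstein, and Griffeth \cite{Griffeth} has recently proved the $n!$ theorem with Cherednik algebras. To our knowledge these works do not give the vanishing theorem.

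We prove (A), (B), (C), (D) and the cohomology formulas for all $X$, $L$, $n$ and $k$, without assuming any of the results just mentioned. From the theory of Hilbert schemes we take only Fogarty's theorem and the description of the nested Hilbert scheme as a projectivized ideal sheaf.

The idea is to replace the structure sheaf of the universal subscheme by its ideal $\mc I$. Consider the direct image $K_{n,k}$ of $\mc I^{\boxtimes k}$ under $B^n\times X^k\to X^n\times X^k$. The vanishing theorem follows formally if $K_{n,k}$ has no cohomology in degrees $\ge k$, for all $k\ge1$. The dimension of the fibres shows only that it has none in degrees $\ge n$. We prove that
$$K_{n,k}\simeq K_{k,n},$$
which turns the second bound into the first. The two complexes agree outside codimension $4$, and a depth estimate shows that both are obtained from there by the same sequence of direct images and truncations. The estimate needs a Cohen--Macaulay variety. We therefore work on a variety $Y^n$ over $B^n$, built from $B^{n-1}$, and deduce the Gorenstein property of $B^n$ in the same induction.

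The symmetry of $K_{n,k}$ and its use are, as far as we know, new. The other ideas have the following sources. For equivariant Euler characteristics on $\mathbb A^2$ the symmetry is a known form of Macdonald--Koornwinder duality; see \cite[Proposition 3.1]{Arbesfeld} and the references there. The extension by truncations is the coherent analogue \cite{AB} of Deligne's construction, and our argument imitates the comparison of small resolutions in \cite{GM}. The induction through $Y^n$, with duality as its last step, is Haiman's \cite{Haiman2001}. He too combines fibre dimensions with local cohomology, but obtains the depth he needs from polygraphs. The passage from the vanishing theorem to (A) and (B), and the final cohomology computations, follow \cite{Scala}. The method for (C) and (D) is that of \cite{Krug}. All these steps are proved here in full.

Section \ref{sect:prel} collects the preliminaries. Section \ref{sect:van} contains the symmetry and the vanishing theorem. We prove (A) and (B) in section \ref{sect:image}, (C) and (D) in section \ref{sect:inv}, and the cohomology formulas in section \ref{sect:cohom}.

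\section{Preliminary material}\label{sect:prel}

The ground field is $\CC$, points are closed, and $X$ is a smooth irreducible quasi-projective surface. We write $K\in\DD^{\le a}$ if the cohomology sheaves of $K$ vanish in degrees $>a$. We set $\PP(F)=\mathrm{Proj}\,\mathrm{Sym}\,F$. Obvious pull-backs of vector bundles are often left out of the notation.

\subsection{Hilbert schemes of points}
By Fogarty's theorem \cite{Fogarty}, $X^{[n]}$ is smooth and irreducible of dimension $2n$. The morphism $\mu$ is projective, and is an isomorphism over the reduced cycles. Let $\Xi\subseteq X^{[n]}\times X$ be the universal subscheme and $\mc I_n$ its ideal. The bundle $L^{[n]}$ is the direct image of $\FS_\Xi\tens L$ on $X^{[n]}$, and a section $s$ of $L$ gives a section $s^{[n]}$ of $L^{[n]}$. Put $\mc N_n=\det\FS_X^{[n]}$.

We use the following standard facts \cite[\S1]{EGL}. They are stated there for projective surfaces and pass to open subsets, hence to $X$. There is a resolution by vector bundles
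\begin{equation}\label{eq:res}
0\lra\mc E_1\lra\mc E_0\lra\mc I_n\lra0,\qquad \mathrm{rk}\,\mc E_0=\mathrm{rk}\,\mc E_1+1 .
\end{equation}
The scheme $X^{[n-1,n]}$ of pairs $\xi'\subset\xi$ of lengths $n-1$ and $n$ is $\PP(\mc I_{n-1})$. It maps to $X^{[n-1]}\times X$ by $\xi'$ and the residual point. If $\mc L$ is its tautological line bundle and $\gamma$ is the graph of the residual point, then on $X^{[n-1,n]}\times X$ the two universal ideals fit in an exact sequence
\begin{equation}\label{eq:nested}
0\lra\mc I_n\lra\mc I_{n-1}\lra\gamma_*\mc L\lra0 .
\end{equation}
The last map is restriction to the graph followed by the tautological quotient. In particular $\mc N_n\simeq\mc N_{n-1}\tens\mc L$.

\begin{remark}\label{rem:base}
For a morphism $T\to X^{[n]}$, let $\Xi_T\subseteq T\times X$ be the induced family and $\mc I_{(T)}$ its ideal. By flatness, $\mc I_{(T)}$ is both the ordinary and the derived pull-back of $\mc I_n$, and (\ref{eq:res}) and (\ref{eq:nested}) remain exact after base change. If $T$ is integral and the general member of the family is reduced, then $\Xi_T$ is reduced, because it is flat over $T$ with reduced generic fibre.
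\end{remark}

\begin{remark}\label{rem:affine}
Every finite subset of $X$ lies in an affine open set $U$, and $\mu^{-1}(S^nU)=U^{[n]}$. Statements that are local over $X^n$ or $S^nX$ may therefore be checked for affine $X$. In that case $\mc N_n$ is ample. Indeed, fix generators of $\CC[X]$ and let $V_d$ be the span of the monomials of degree $\le d$. Then $V_{n-1}$ surjects onto every $H^0(\FS_\xi)$, so the kernel of $V_n\to H^0(\FS_\xi)$ generates the ideal of $\xi$. Hence $\mc N_n$ is the pull-back of the Pl\"ucker bundle by an injective, thus quasi-finite, morphism to a Grassmannian.
\end{remark}

\subsection{Coherent cohomology}
Besides base change, the projection formula and Serre's theorems on ample bundles, we need three general facts.
\begin{enumerate}
\item[(T1)] If $\rho$ is proper and $F$ is coherent, then $R^i\rho_*F$ vanishes near a point $z$ for $i>\dim\rho^{-1}(z)$. This follows from the theorem on formal functions.
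\item[(T2)] Let $T$ be a closed subset of codimension $\ge d$ in a Cohen--Macaulay variety, and let $F$ be a coherent sheaf having a locally free resolution of length $m$ near each point of $T$. Then the local cohomology sheaves $\mc H^i_T(F)$ vanish for $i<d-m$. For $m=0$ this is \cite[Theorem 3.8]{HartshorneLC}, and the long exact sequence gives the general case.
\item[(T3)] If $g:Y\to B$ is a proper morphism of varieties with $\RR g_*\FS_Y=\FS_B$, then the dualizing complexes satisfy $\RR g_*\omega_Y^\bullet\simeq\omega_B^\bullet$. A variety is Gorenstein exactly when its dualizing complex is a shifted line bundle \cite{HartshorneRD}.
\end{enumerate}

\subsection{Isospectral Hilbert schemes}
Write the points of $X^n\times X$ as $(x_1,\dots,x_n,y)$. Let $D_i=\{x_i=y\}$, and let $D=D_1\cup\dots\cup D_n$ with its reduced structure.

\begin{definition}
We denote by $(*_n)$ the conjunction of the following two statements.
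\begin{enumerate}
\item $B^n$ is integral and Gorenstein of dimension $2n$, and $\omega_{B^n}\simeq p^*\omega_{X^n}\tens\mc N_n^{-1}$.
\item Pull-back of functions gives $\RR p_*\FS_{B^n}=\FS_{X^n}$ and $\RR(p\times\id)_*\mc I_{(B^n)}=\mc I_D$.
\end{enumerate}
\end{definition}

Since $B^0$ is a point, $(*_0)$ holds. We shall prove $(*_n)$ by induction in section \ref{sect:van}. For $n\ge1$ set
$$Y^n=B^{n-1}\times_{X^{[n-1]}}X^{[n-1,n]}=\PP(\mc I_{(B^{n-1})}),\qquad
r:Y^n\xrightarrow{\ \sigma\ }B^{n-1}\times X\xrightarrow{\ p\times\id\ }X^n .$$
The points of $Y^n$ are the tuples $(\xi'\subset\xi;x_1,\dots,x_n)$ with $\mu(\xi')=x_1+\dots+x_{n-1}$ and $\mu(\xi)=x_1+\dots+x_n$. We map $Y^n$ to $X^{[n]}$ by $\xi$. The morphism $r$ is projective, and is an isomorphism over the locus where the $x_i$ are distinct. The next lemma is well known; the argument is that of Ellingsrud and Str\o mme \cite{ES}.

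\begin{lemma}\label{lem:fibre}
If $x\in X^n$ has exactly $s$ distinct coordinates, then $\dim r^{-1}(x)\le n-s$.
\end{lemma}
\begin{proof}
Let $d_l$ be the dimension of the space of pairs $\xi'\subset\xi$ of lengths $l-1$ and $l$ supported at a given point. Take such a $\xi$, with $l\ge1$. The minimal resolution of $\FS_\xi$ over the local ring has ranks $1,i+1,i$, where $i$ is the dimension of the socle. So the subschemes of colength one in $\xi$ form a $\PP^{i-1}$, and the subschemes of length $l+1$ containing $\xi$, with the same support, form a $\PP^i$. Stratifying by $i$ gives $d_{l+1}=d_l+1$. As $d_1=0$, we get $d_l=l-1$. The space of all $\xi$ is an image of the space of pairs, so it has dimension $\le l-1$ too. Now decompose a point of $r^{-1}(x)$ along the $s$ points of its support and add the bounds.
\end{proof}

\begin{lemma}\label{lem:Y}
Assume $(*_{n-1})$. Then $Y^n$ is integral and Gorenstein of dimension $2n$, and $\omega_{Y^n}\simeq r^*\omega_{X^n}\tens\mc N_n^{-1}$. The natural maps $\FS\to\RR\sigma_*\FS$ and $\mc I_{(B^{n-1})}\to\RR\sigma_*\mc L$ are isomorphisms.
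\end{lemma}
\begin{proof}
Take a resolution (\ref{eq:res}) of $\mc I_{n-1}$ and let $e=\mathrm{rk}\,\mc E_1$. In the $\PP^e$-bundle $\PP(\mc E_0)$ over $B^{n-1}\times X$, the scheme $Y^n$ is the zero scheme of $\mc E_1\to\FS(1)$. All its components therefore have dimension $\ge2n$. By lemma \ref{lem:fibre}, the part of $Y^n$ over the points with $s<n$ distinct coordinates has dimension $\le n+s<2n$. Hence $Y^n$ is irreducible of dimension $2n$ and generically reduced. It is thus cut out by a regular section in a Gorenstein variety, so it is Gorenstein, and then reduced.

The adjunction formula gives
$$\omega_{Y^n}\simeq\sigma^*\big(\omega_{B^{n-1}\times X}\tens\det\mc E_0\tens\det\mc E_1^{-1}\big)\tens\mc L^{-1}.$$
The two determinants are isomorphic outside codimension $2$ on the smooth variety $X^{[n-1]}\times X$, hence isomorphic. The formula for $\omega_{Y^n}$ now follows from $\mc N_n\simeq\mc N_{n-1}\tens\mc L$.

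Finally, the Koszul resolution of $\FS_{Y^n}$ has terms $\Lambda^i\mc E_1\tens\FS(-i)$ for $0\le i\le e$, and $\FS(-1),\dots,\FS(-e)$ have no cohomology on $\PP^e$. Its direct image is therefore $\FS$, and that of its twist by $\FS(1)$ is $[\mc E_1\to\mc E_0]$.
\end{proof}

Once $Y^n$ is known to be reduced, forgetting $\xi'$ defines a projective morphism $g:Y^n\to B^n$ with $r=p\circ g$. It is surjective, since a finite scheme has a subscheme of colength one at each point of its support.

\section{The symmetry and the vanishing theorem}\label{sect:van}

For $n\ge1$ and $k\ge0$, consider $\rho=r\times\id:Y^n\times X^k\to X^n\times X^k$. Write $y_1,\dots,y_k$ for the coordinates on $X^k$. Let $Z_j\subseteq Y^n\times X^k$ be the inverse image of $\Xi_{Y^n}$ under the $j$-th projection to $Y^n\times X$, and let $Z_J=\bigcap_{j\in J}Z_j$ as a scheme. We define
$$F_{n,k}=\mc I_{Z_1}\tens\cdots\tens\mc I_{Z_k},\qquad K_{n,k}=\RR\rho_*F_{n,k}.$$
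The sheaves $\mc I_{Z_j}$ and $\FS_{Z_j}$ are flat over $Y^n$, and for different $j$ they come from different factors of $X^k$. So there are no higher Tor sheaves among them. This has two consequences. By (\ref{eq:res}), $F_{n,k}$ has a locally free resolution of length $k$. Also, the tensor product of the complexes $[\FS\to\FS_{Z_j}]$ gives an exact sequence
\begin{equation}\label{eq:cube}
0\lra F_{n,k}\lra\FS\lra\bigoplus_{|J|=1}\FS_{Z_J}\lra\cdots\lra\bigoplus_{|J|=k-1}\FS_{Z_J}\lra\FS_Z\lra0,
\end{equation}
where $Z=Z_{\{1,\dots,k\}}$ is the $k$-fold fibre power of $\Xi_{Y^n}$ over $Y^n$.

\subsection{The case $k\le1$}

\begin{pps}\label{pps:k1}
Assume $(*_{n-1})$. Then pull-back of functions gives $K_{n,0}=\FS_{X^n}$ and $K_{n,1}=\mc I_D$.
\end{pps}
\begin{proof}
The first equality follows from lemma \ref{lem:Y} and $(*_{n-1})$. For the second, let $\mc I'$ be the pull-back of $\mc I_{(B^{n-1})}$ to $B^{n-1}\times X\times X$ under $(b,x_n,y)\mapsto(b,y)$. Pull (\ref{eq:nested}) back to $Y^n\times X$ and apply $\RR(\sigma\times\id)_*$. By lemma \ref{lem:Y}, its last map becomes the restriction $\mc I'\to\mc I'|_{\{x_n=y\}}$. This is also the derived restriction, because $\{x_n=y\}$ is a section of the projection above. Therefore
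$$\RR(\sigma\times\id)_*\mc I_{(Y^n)}\simeq\mc I'\tens^L\mc I_{\{x_n=y\}} .$$
The projection formula and $(*_{n-1})$ give $K_{n,1}\simeq\mc I_{D_1\cup\dots\cup D_{n-1}}\tens^L\mc I_{D_n}\in\DD^{\le0}$. So $K_{n,1}$ is the subsheaf $\rho_*\mc I_{(Y^n)}$ of $\rho_*\FS=\FS$. It consists of the functions whose pull-back vanishes on $\Xi_{Y^n}$. This scheme is reduced by remark \ref{rem:base} and its image is $D$, so the subsheaf is $\mc I_D$.
\end{proof}

\subsection{The symmetry}

\begin{theorem}\label{thm:sym}
Let $n,k\ge1$, and assume $(*_{n-1})$ and $(*_{k-1})$. Then $K_{n,k}\simeq K_{k,n}$ under the exchange of factors $X^n\times X^k\simeq X^k\times X^n$.
\end{theorem}
\begin{proof}
For a point $z=(x_1,\dots,x_n,y_1,\dots,y_k)$ put
$$c(z)=n+k-\#\{x_1,\dots,x_n,y_1,\dots,y_k\}.$$
The open sets $U_c=\{z: c(z)\le c\}$ increase with $c$, and $U_{n+k-1}$ is the whole space. Let $\iota_c:U_{c-1}\to U_c$ be the inclusion, and let $W$ be the reduced union of the diagonals $\{x_i=y_j\}$. We show that $K=K_{n,k}$ satisfies
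\begin{equation}\label{eq:IC}
K|_{U_1}\simeq\mc I_W|_{U_1},\qquad K|_{U_c}\simeq\tau_{\le c-2}\,\RR\iota_{c*}\big(K|_{U_{c-1}}\big)\quad\text{for }c\ge2 .
\end{equation}
These formulas determine $K$ up to isomorphism. They apply equally to $K_{k,n}$, and the exchange of factors preserves $W$ and the $U_c$. So they imply the theorem.

Attach to $z$ two more numbers,
$$f(z)=n-\#\{x_1,\dots,x_n\},\qquad m(z)=\#\big\{j: y_j\in\{x_1,\dots,x_n\}\big\}.$$
The number of distinct coordinates of $z$ is at most $(n-f(z))+(k-m(z))$, that is,
\begin{equation}\label{eq:count}
f(z)+m(z)\le c(z).
\end{equation}
By lemma \ref{lem:fibre}, $\dim\rho^{-1}(z)\le f(z)$. If $y_j\notin\{x_1,\dots,x_n\}$, then $\mc I_{Z_j}=\FS$ over a neighbourhood of $z$. Hence, over a neighbourhood of $z$, the sheaf $F_{n,k}$ is the pull-back of $F_{n,m(z)}$ by the projection forgetting these $y_j$. By flat base change, $K$ is there the pull-back of $K_{n,m(z)}$.

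\emph{Step 1: the cohomology of $K$.} If $m(z)\le1$, proposition \ref{pps:k1} shows that near $z$ the complex $K$ is the subsheaf $\rho_*F_{n,k}$ of $\FS$, and that this subsheaf is $\mc I_W$. By (\ref{eq:count}) this applies to every $z\in U_1$, which proves the first formula in (\ref{eq:IC}). If $m(z)\ge2$, then $f(z)\le c(z)-2$, so $K\in\DD^{\le c(z)-2}$ near $z$ by (T1). Together the two cases give
\begin{equation}\label{eq:support}
K|_{U_c}\in\DD^{\le c-2}\qquad\text{for }c\ge2 .
\end{equation}

\emph{Step 2: the depth of $K$.} The set $U_c\setminus U_{c-1}$ is a disjoint union of closed subsets $\Sigma$ of $U_c$, one for each partition of the coordinates into $n+k-c$ groups of equal ones. Each $\Sigma$ has codimension $2c$, and $f$ and $m$ are constant on it. So $T=\rho^{-1}(\Sigma)$ has codimension $\ge2c-f$ in $\rho^{-1}(U_c)$, which is a Cohen--Macaulay variety of dimension $2n+2k$ by lemma \ref{lem:Y}. Near $T$ the sheaf $F_{n,k}$ has a locally free resolution of length $m$. By (T2), $\mc H^i_T(F_{n,k})=0$ for $i<2c-f-m$, and by (\ref{eq:count}) this includes all $i<c$. The functors of sections with support satisfy $\RR\underline\Gamma_\Sigma\circ\RR\rho_*=\RR\rho_*\circ\RR\underline\Gamma_T$, and $\rho_*$ is left exact. Therefore
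\begin{equation}\label{eq:depth}
\mc H^i_{U_c\setminus U_{c-1}}(K|_{U_c})=0\qquad\text{for }i<c .
\end{equation}

\emph{Step 3.} By (\ref{eq:depth}) and the long exact sequence of local cohomology, the map $K|_{U_c}\to\RR\iota_{c*}(K|_{U_{c-1}})$ is an isomorphism on cohomology sheaves of degree $\le c-2$. With (\ref{eq:support}), this is the second formula in (\ref{eq:IC}).
\end{proof}

\subsection{The general case}

\begin{pps}\label{pps:van}
Assume $(*_l)$ for all $l<n$. For every $k\ge0$ we have $R^i\rho_*\FS_Z=0$ for $i>0$, and the map $\FS_{X^n\times X^k}\to\rho_*\FS_Z$ is surjective.
\end{pps}
\begin{proof}
We use induction on $k$. The case $k=0$ is in proposition \ref{pps:k1}. For $k\ge1$ we have
\begin{equation}\label{eq:bound}
K_{n,k}\in\DD^{\le k-1}.
\end{equation}
Indeed, lemma \ref{lem:fibre} and (T1) give $K_{n,k}\in\DD^{\le n-1}$, which suffices if $k\ge n$. If $k<n$, theorem \ref{thm:sym} applies, and $K_{n,k}\simeq K_{k,n}\in\DD^{\le k-1}$ for the same reason.

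The resolution (\ref{eq:cube}) gives a spectral sequence
$$E_1^{a,b}=\bigoplus_{|J|=a}R^b\rho_*\FS_{Z_J}\ \Longrightarrow\ H^{a+b}(K_{n,k}),\qquad0\le a\le k .$$
By induction and flat base change, for $|J|<k$ the sheaf $\FS_{Z_J}$ has no higher direct images and $\rho_*\FS_{Z_J}$ is a quotient of $\FS$. So the only differential meeting the column $a=k$ is $d_1:E_1^{k-1,0}\to E_1^{k,0}$. By (\ref{eq:bound}) this column is zero at $E_\infty$. Hence $R^b\rho_*\FS_Z=0$ for $b>0$, and $d_1$ is surjective. As $d_1$ is a signed sum of restriction maps, its image is the image of $\FS$.
\end{proof}

\begin{crl}\label{crl:van}
Assume $(*_l)$ for all $l<n$, and let $X$ be affine. Then $H^i(Y^n,(L^{[n]})^{\tens k})=0$ for $i>0$, and the $\CC[X^n]$-module $H^0(Y^n,(L^{[n]})^{\tens k})$ is generated by the sections $s_1^{[n]}\tens\cdots\tens s_k^{[n]}$ with $s_j\in H^0(L)$.
\end{crl}
\begin{proof}
The scheme $Z$ is finite over $Y^n$, and the direct image of $\FS_Z\tens L^{\boxtimes k}$ on $Y^n$ is $(L^{[n]})^{\tens k}$. Therefore $H^i(Y^n,(L^{[n]})^{\tens k})=H^0(X^n\times X^k,R^i\rho_*\FS_Z\tens L^{\boxtimes k})$, and proposition \ref{pps:van} applies.
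\end{proof}

We can now close the induction. The statement is due to Haiman \cite{Haiman2001,Haiman2002}.

\begin{theorem}\label{thm:haiman}
For every $n\ge1$, statement $(*_n)$ holds and $\RR g_*\FS_{Y^n}=\FS_{B^n}$.
\end{theorem}
\begin{proof}
Assume $(*_l)$ for all $l<n$. To compute $\RR g_*\FS_{Y^n}$ we may take $X$ affine. Then $B^n$ is projective over the affine variety $X^n$, and $\mc N_n$ is ample on $B^n$, by remark \ref{rem:affine} and the finiteness of $q$. In characteristic zero, $\mc N_n^d$ is a direct summand of $(\FS_X^{[n]})^{\tens nd}$ for $d\ge 0$. The generators in corollary \ref{crl:van} are pulled back from $B^n$. Hence $H^i(Y^n,\mc N_n^d)=0$ for $i>0$, and $H^0(B^n,\mc N_n^d)\to H^0(Y^n,\mc N_n^d)$ is surjective.

For large $d$, Serre's theorems show that each sheaf $R^ig_*\FS_{Y^n}\tens\mc N_n^d$ is globally generated, with space of sections $H^i(Y^n,\mc N_n^d)$. So $R^ig_*\FS_{Y^n}=0$ for $i>0$, and $\FS_{B^n}\to g_*\FS_{Y^n}$ is surjective. This map is also injective, because $B^n$ is reduced and $g$ is surjective.

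Return to arbitrary $X$. The scheme $B^n$ is reduced, is the image of $Y^n$, and is birational to $X^n$, so it is integral of dimension $2n$. By (T3), lemma \ref{lem:Y} and the projection formula,
$$\omega^\bullet_{B^n}\simeq\RR g_*g^*\big(p^*\omega_{X^n}\tens\mc N_n^{-1}\big)[2n]\simeq p^*\omega_{X^n}\tens\mc N_n^{-1}[2n].$$
This proves the first part of $(*_n)$. The projection formula also gives $\RR(g\times\id)_*\mc I_{(Y^n)}=\mc I_{(B^n)}$, so the second part is proposition \ref{pps:k1}.
\end{proof}

\begin{remark}\label{rem:B}
All the statements of this section are now unconditional. By the projection formula, corollary \ref{crl:van} holds with $B^n$ in place of $Y^n$. Also $q$ is flat, being finite and surjective from a Cohen--Macaulay variety to a smooth one, so $\bkrh=\RR p_*\circ q^*$ is well defined. We shall not use that it is an equivalence.
\end{remark}

\section{The BKR transform of tensor powers of a tautological bundle}\label{sect:image}

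\subsection{The case $k=1$}
For $\emptyset\ne I\subseteq\{1,\dots,n\}$, let $\Delta_I\subseteq X^n$ be the locus where the $x_i$ with $i\in I$ coincide. Let $L_I$ be the pull-back of $L$ to $\Delta_I$ by this common coordinate. Scala's complex is
$$\mc C^a_L=\bigoplus_{|I|=a+1}L_I\quad(a\ge0),\qquad(\partial u)_J=\sum_{i\in J}(-1)^{\#\{h\in J\,:\,h<i\}}\,u_{J\setminus\{i\}}|_{\Delta_J}.$$
The group $\perm_n$ acts on it as on alternating \v Cech cochains. In particular, a transposition of two elements of $I$ acts on $L_I$ by $-1$.

\begin{theorem}\label{thm:A}
There is an isomorphism $\bkrh(L^{[n]})\simeq\mc C^\bullet_L$ in $\DD^b_{\perm_n}(X^n)$, and both sides are concentrated in degree $0$.
\end{theorem}
\begin{proof}
By $(*_n)$, pull-back of functions is an equivariant isomorphism $\FS_D\simeq\RR(p\times\id)_*\FS_{\Xi_{B^n}}$. The bundle $q^*L^{[n]}$ is the direct image of $\FS_{\Xi_{B^n}}\tens L$. Hence $\bkrh(L^{[n]})\simeq\pr_*(\FS_D\tens L)$, where $\pr:D\to X^n$ is the finite projection.

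The $D_i$ meet transversally. So, with $D_I=\bigcap_{i\in I}D_i$, the derived tensor product of the complexes $[\FS\to\FS_{D_i}]\simeq\mc I_{D_i}$ is the \v Cech complex
$$\FS\lra\bigoplus_{|I|=1}\FS_{D_I}\lra\bigoplus_{|I|=2}\FS_{D_I}\lra\cdots,$$
starting in degree $0$. A derived tensor product of sheaves lies in $\DD^{\le0}$, so this complex is exact in positive degrees. Removing its first term gives an equivariant right resolution of $\FS_D$. The projection maps $D_I$ isomorphically to $\Delta_I$. So the exact functor $\pr_*(-\tens L)$ takes this resolution to $\mc C^\bullet_L$.
\end{proof}

As $B^n$ is reduced, the points $x_1,\dots,x_n$ define sections of $\Xi_{B^n}\to B^n$. Restriction to them is an equivariant map
$$\ev:q^*L^{[n]}\lra p^*\mc C^0_L ,$$
which is an isomorphism where the $x_i$ are distinct. By construction, $p_*(\ev):p_*q^*L^{[n]}\to\mc C^0_L$ is the augmentation of the resolution in theorem \ref{thm:A}.

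\subsection{The general case}
Take the $k$-th derived tensor power of the counit $\mathbf Lp^*\RR p_*q^*L^{[n]}\to q^*L^{[n]}$. By adjunction and theorem \ref{thm:A}, it defines the natural morphism
$$\alpha:\mc C^\bullet_L\tens^L\cdots\tens^L\mc C^\bullet_L\lra\bkrh\big((L^{[n]})^{\tens k}\big)$$
in $\DD^b_{\perm_n}(X^n)$. Its source lies in $\DD^{\le0}$ and is the abutment of the hyperderived spectral sequence
\begin{equation}\label{eq:ss}
E_1^{a,b}=\bigoplus_{i_1+\dots+i_k=a}\Tor_{-b}(\mc C_L^{i_1},\dots,\mc C_L^{i_k}).
\end{equation}

\begin{theorem}\label{thm:B}
Let $k\ge1$.
\begin{enumerate}
\item $R^ip_*q^*\big((L^{[n]})^{\tens k}\big)=0$ for $i>0$.
\item The map $H^0(\alpha):(p_*q^*L^{[n]})^{\tens k}\to p_*q^*\big((L^{[n]})^{\tens k}\big)$ is surjective, and its kernel is the torsion subsheaf.
\item The sheaf $p_*q^*\big((L^{[n]})^{\tens k}\big)$ is $\perm_n\times\perm_k$-equivariantly isomorphic to the term $E^{0,0}_\infty$ of (\ref{eq:ss}).
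\end{enumerate}
In particular the cone of $\alpha$ is acyclic in degrees $\ge0$.
\end{theorem}
\begin{proof}
The map $H^0(\alpha)$ is multiplication of sections. So the vanishing and the surjectivity, which can be checked for affine $X$, are corollary \ref{crl:van} on $B^n$ (remark \ref{rem:B}).

Since $E_1^{a,b}=0$ for $a<0$, the term $E^{0,0}_\infty$ is the image of the edge map $(p_*q^*L^{[n]})^{\tens k}\to E_1^{0,0}=(\mc C^0_L)^{\tens k}$. This map is the $k$-th tensor power of the augmentation. It is generically an isomorphism and its target is locally free, so its kernel is the torsion subsheaf. It factors as the surjection $H^0(\alpha)$ followed by the $\perm_n\times\perm_k$-equivariant map $p_*(\ev^{\tens k})$, which is injective because $B^n$ is integral. This proves (2) and (3).
\end{proof}

Taking isotypic components gives $\bkrh(S^\lambda L^{[n]})\simeq(E^{0,0}_\infty\tens V_\lambda)^{\perm_k}$ for every partition $\lambda$ of $k$. Here $S^\lambda$ is the Schur functor and $V_\lambda$ the irreducible representation of $\perm_k$ attached to $\lambda$.

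\section{Invariants}\label{sect:inv}

Let $\pi:X^n\to S^nX$ be the quotient map. For an equivariant complex $M$ on $X^n$ we write $M^{\perm_n}$ for $(\pi_*M)^{\perm_n}$; this functor is exact. Symmetric and exterior powers of vector spaces are viewed as spaces of invariant and anti-invariant tensors. If a finite group permutes the summands of a direct sum transitively, then projection identifies the invariants with the invariants of one summand under its stabilizer. We use this without comment.

\subsection{A preliminary lemma}
The following lemma, and its use with the projection formula, are due to Krug \cite[Theorem 1.1]{Krug}. We give a direct proof.

\begin{lemma}\label{lem:krug}
For $0\le k\le n$, the map $\Lambda^kL^{[n]}\to(q_*p^*\Lambda^k\mc C^0_L)^{\perm_n}$ induced by $\Lambda^k\ev$ is an isomorphism.
\end{lemma}
\begin{proof}
Over the locus of reduced subschemes, $q$ is an $\perm_n$-torsor and $\ev$ is invertible. So the map is generically an isomorphism, hence injective. For surjectivity let $X$ be affine. Since $B^n$ is closed in $X^{[n]}\times X^n$, the target is generated by the sections coming from
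$$M=H^0(X^n,\Lambda^k\mc C^0_L)^{\perm_n}\simeq\Lambda^kH^0(L)\tens S^{n-k}\CC[X].$$
The isomorphism is projection to the summand $L_1\tens\cdots\tens L_k$. The image of $s_1^{[n]}\wedge\dots\wedge s_k^{[n]}$ comes from $\det(s_i(x_j))\tens1$, and these elements span $\Lambda^kH^0(L)\tens1$. Functions on $S^nX$ are functions on $X^{[n]}$, so it suffices to show that $\Lambda^kH^0(L)\tens1$ generates $M$ over $S^n\CC[X]$.

The algebra $S^{n-k}\CC[X]$ is spanned by the products $u(x_{k+1})\cdots u(x_n)$ with $u\in\CC[X]$. By Newton's identities it is therefore generated by the sums $u(x_{k+1})+\dots+u(x_n)$. Each such sum is the difference of an element of $S^n\CC[X]$ and an element of $S^k\CC[X]$. As $\Lambda^kH^0(L)$ is an $S^k\CC[X]$-module, the claim follows.
\end{proof}

Let $F$ be a vector bundle on $X^{[n]}$. The lemma, the equality $\mu q=\pi p$, and the projection formula for $q$ and $p$ give
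\begin{equation}\label{eq:proj}
\RR\mu_*(F\tens\Lambda^kL^{[n]})\simeq\big(\RR(\mu q)_*(q^*F\tens p^*\Lambda^k\mc C^0_L)\big)^{\perm_n}\simeq\big(\bkrh(F)\tens\Lambda^k\mc C^0_L\big)^{\perm_n}.
\end{equation}
The case $k=0$ reads $\RR\mu_*F\simeq\bkrh(F)^{\perm_n}$. So theorem \ref{thm:B} also describes the derived direct image under $\mu$ of every tensor power and every Schur functor of $L^{[n]}$.

\subsection{The double tensor power and the exterior powers}

\begin{theorem}\label{thm:C}
We have $R^i\mu_*(L^{[n]}\tens L^{[n]})=0$ for $i>0$, and $\ev\tens\ev$ induces an exact sequence
$$0\lra\mu_*(L^{[n]}\tens L^{[n]})\lra(\mc C^0_L\tens\mc C^0_L)^{\perm_n}\xrightarrow{\ \partial\tens\id\ }(\mc C^1_L\tens\mc C^0_L)^{\perm_n}\lra0 .$$
\end{theorem}
\begin{proof}
Take $F=L^{[n]}$ and $k=1$ in (\ref{eq:proj}). By theorem \ref{thm:A}, $\RR\mu_*(L^{[n]}\tens L^{[n]})\simeq(\mc C^\bullet_L\tens\mc C^0_L)^{\perm_n}$. This complex is exact in positive degrees, because $\mc C^\bullet_L$ is and $\mc C^0_L$ is locally free. If $I\setminus\{j\}$ contains two elements, their transposition acts by $-1$ on $L_I\tens L_j$, so this summand contributes no invariants. This is always so when $|I|\ge3$. Hence the terms of degree $\ge2$ vanish.
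\end{proof}

\begin{theorem}\label{thm:D}
For $0\le k\le n$ we have $\RR\mu_*(\Lambda^kL^{[n]})\simeq(\Lambda^k\mc C^0_L)^{\perm_n}$.
\end{theorem}
\begin{proof}
Take $F=\FS$ in (\ref{eq:proj}) and use $\bkrh(\FS)=\FS$, which is part of $(*_n)$.
\end{proof}

\section{Cohomology}\label{sect:cohom}

Let $A$ be a second line bundle on $X$. The bundle $A^{\boxtimes n}$ descends to a line bundle $A^{(n)}$ on $S^nX$, and we put $\mc D_A=\mu^*A^{(n)}$. For an equivariant sheaf $M$ on $X^n$,
\begin{equation}\label{eq:coh}
H^*(S^nX,M^{\perm_n}\tens A^{(n)})=H^*(X^n,M\tens A^{\boxtimes n})^{\perm_n}.
\end{equation}
Symmetric and exterior powers of cohomology are taken in the graded sense, and $u_1\cdots u_l$ denotes the average of $u_1\tens\cdots\tens u_l$ over $\perm_l$.

\subsection{The double tensor power}
In this subsection $n\ge2$.

\begin{theorem}\label{thm:long}
There is a long exact sequence
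\begin{multline*}
\cdots\lra H^*(X^{[n]},L^{[n]}\tens L^{[n]}\tens\mc D_A)\lra
\begin{array}{c}H^*(L^{\tens2}\tens A)\tens S^{n-1}H^*(A)\\ \oplus\\ H^*(L\tens A)^{\tens2}\tens S^{n-2}H^*(A)\end{array}\\
\xrightarrow{\ (\theta_1,\theta_2)\ }H^*(L^{\tens2}\tens A^{\tens2})\tens S^{n-2}H^*(A)\lra H^{*+1}(X^{[n]},L^{[n]}\tens L^{[n]}\tens\mc D_A)\lra\cdots
\end{multline*}
in which $\theta_2(\beta\tens\beta'\tens v)=\beta\beta'\tens v$ and, for $u_i$ of degree $d_i$,
$$\theta_1(\beta\tens u_1\cdots u_{n-1})=\frac1{n-1}\sum_{i=1}^{n-1}(-1)^{d_i(d_1+\dots+d_{i-1})}\,\beta u_i\tens u_1\cdots\widehat{u_i}\cdots u_{n-1}.$$
\end{theorem}
\begin{proof}
Tensor the sequence of theorem \ref{thm:C} with $A^{(n)}$, take cohomology and apply (\ref{eq:coh}). The summands of $\mc C^0_L\tens\mc C^0_L$ form two orbits, those of $L_1\tens L_1$ and $L_2\tens L_1$, with stabilizers $\perm_{n-1}$ and $\perm_{n-2}$. By the proof of theorem \ref{thm:C}, the only orbit in $\mc C^1_L\tens\mc C^0_L$ that contributes is that of $L_{\{1,2\}}\tens L_1$, with stabilizer $\perm_{n-2}$. The K\"unneth formula gives the terms of the sequence. On these summands $\partial\tens\id$ is $(u,v)\mapsto(v-u)|_{\Delta_{\{1,2\}}}$, and restriction to the diagonal is the cup product. After a change of sign on the first summand, this map is $(\theta_1,\theta_2)$.
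\end{proof}

\begin{theorem}
Fix $x_0\in X$, and let $\mc J$ be the kernel of the map $S^{n-1}H^*(\FS_X)\to S^{n-2}H^*(\FS_X)$ given by restriction to $x_0+S^{n-2}X\subseteq S^{n-1}X$. There is an isomorphism of graded $\perm_2$-representations
$$H^*(X^{[n]},L^{[n]}\tens L^{[n]})\simeq\big(H^*(L^{\tens2})\tens\mc J\big)\oplus\big(H^*(L)^{\tens2}\tens S^{n-2}H^*(\FS_X)\big),$$
where $\perm_2$ acts trivially on the first summand and exchanges the factors $H^*(L)$ in the second.
\end{theorem}
\begin{proof}
Take $A=\FS_X$ in theorem \ref{thm:long}. Write $H=H^*(\FS_X)=\CC t\oplus H'$, where $t$ is the unit and $H'$ is the kernel of restriction to $x_0$. Then $S^\bullet H=\CC[t]\tens S^\bullet H'$, and restriction to $x_0+S^{n-2}X$ is $\frac1{n-1}\partial/\partial t$. So $S^{n-1}H=\mc J\oplus tS^{n-2}H$. For $w\in S^{n-2-i}H'$ we have
$$\theta_1(\beta\tens t^{i+1}w)=\tfrac{i+1}{n-1}\,\beta\tens t^iw+(\text{terms whose second factor is divisible by }t^{i+1}).$$
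By triangularity, $\theta_1$ maps $Q=H^*(L^{\tens2})\tens tS^{n-2}H$ isomorphically onto $H^*(L^{\tens2})\tens S^{n-2}H$. Hence the required cohomology is the kernel of $(\theta_1,\theta_2)$, and it maps isomorphically to the quotient of the middle term by $Q$. This is the stated isomorphism. It is equivariant, because $\ev\tens\ev$ commutes with the exchange of factors, and the exchange is the identity on $L_1\tens L_1$, hence on $Q$.
\end{proof}

\subsection{Exterior powers}

\begin{theorem}
For $0\le k\le n$ there is an isomorphism of graded vector spaces
$$H^*(X^{[n]},\Lambda^kL^{[n]}\tens\mc D_A)\simeq\Lambda^kH^*(L\tens A)\tens S^{n-k}H^*(A).$$
\end{theorem}
\begin{proof}
By theorem \ref{thm:D} and (\ref{eq:coh}), the left side is $H^*(X^n,\Lambda^k\mc C^0_L\tens A^{\boxtimes n})^{\perm_n}$. The summands of $\Lambda^k\mc C^0_L$ form the single orbit of $L_1\tens\cdots\tens L_k$. Its stabilizer is $\perm_k\times\perm_{n-k}$, and the action of $\perm_k$ is twisted by the sign. The K\"unneth formula gives the result.
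\end{proof}

\end{document}
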